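\documentclass[reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{qn}[teo]{Question}
\newtheorem*{rmk}{Remark}
\newtheorem*{ejms}{Examples}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pj}{\mathbf P}

\title[Lyapunov exponents and free groups of diffeomorphisms]{Lyapunov exponents and the dynamical Tits alternative for groups of diffeomorphisms}
\author{Claude}
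\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a symmetric random walk on a finitely generated group $G$ of $C^{1+\alpha}$ diffeomorphisms of a closed manifold. We show that if some ergodic stationary measure has no zero Lyapunov exponent, then two long random words generate a free group with high probability. In even dimension, $G$ also contains a nonabelian free group whenever its derivative cocycle is Zariski dense, whatever the exponents. It follows that for a group of surface diffeomorphisms without nonabelian free subgroups, every ergodic stationary measure has top exponent zero, and is either invariant or carries an invariant measurable line field. This answers a question of \'E.~Ghys outside one degenerate case.
\end{abstract}

\maketitle

\section{Context and contributions}

By a theorem of J.~Tits \cite{tits}, a finitely generated linear group with no nonabelian free subgroup is virtually solvable. Groups of diffeomorphisms do not obey this rule, as the smooth action of Thompson's group $F$ on the circle shows \cite{BS,GS}. What survives on the circle is a dynamical statement, conjectured by \'E.~Ghys and proved by G.~Margulis \cite{margulis}: a group of homeomorphisms of $S^1$ preserves a probability measure or contains a nonabelian free group. Ghys asked whether the same is true for groups of diffeomorphisms of a closed surface, see \cite[Section 1.2]{HM}.

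\begin{ejms}
This dynamical alternative is by now known for many actions on spaces of dimension at most one. It holds for Thompson's group $V$ \cite{HM}, for locally monotone homeomorphisms of compact subsets of the line \cite{MM}, and for actions on dendrites \cite{DM} and on regular curves \cite{SWY}. M.~Gilabert Vio \cite{GV}, whose note is our starting point, proved it for almost automorphisms of locally finite trees. His proof rests on a complete description of the dynamics of each element.

No such description is available for diffeomorphisms in dimension two or more, and the results we know of there assume that the group contains an element of a prescribed kind. J.~Franks and M.~Handel \cite{FH} treat groups of analytic area-preserving diffeomorphisms of $S^2$ containing certain elements of zero entropy. Closest to our work, S.~Hurtado and J.~Xue \cite{HX} show that a group of diffeomorphisms of the $2$-torus containing an Anosov element has a nonabelian free subgroup, unless it virtually preserves the stable or the unstable foliation of that element.
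\end{ejms}

We make no assumption on individual elements, and use the Lyapunov exponents of a random walk instead. Throughout, $M$ is a closed manifold of dimension $d\geq 1$ and $0<\alpha\leq 1$.

\begin{defn}\label{defn:main}
Let $G\leq \Diff^{1+\alpha}(M)$ be finitely generated. A probability measure $\mu$ on $G$ is \emph{admissible} if it is symmetric and its support is a finite generating set. Let $\nu$ be an ergodic $\mu$-stationary probability measure on $M$, so $\nu=\sum_g\mu(g)g_*\nu$, and let $\lambda_1\geq\dots\geq\lambda_d$ be its Lyapunov exponents.
\begin{itemize}
\item We call $\nu$ \emph{hyperbolic} if no $\lambda_i$ is zero.
\item We say that the derivative cocycle is \emph{Zariski dense over $\nu$} if its algebraic hull contains $\SL_d(\R)$. That is, if in some measurable trivialization of $TM$ the matrices $D_xg$ lie in a real algebraic group $H\leq \GL_d(\R)$ for all $g\in G$ and $\nu$-almost all $x$, then $H\supseteq \SL_d(\R)$.
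\end{itemize}
\end{defn}

Ergodic stationary measures exist on every nonempty closed invariant set. Our result for surfaces is the following.

\begin{thmA}\label{teo:surface}
Let $M$ be a closed surface and let $G\leq\Diff^{1+\alpha}(M)$ be finitely generated with no nonabelian free subgroup. Let $\mu$ be admissible and let $\nu$ be an ergodic $\mu$-stationary measure. Then exactly one of the following holds.
\begin{itemize}
\item $\lambda_1=\lambda_2=0$, and $G$ preserves $\nu$.
\item $\lambda_1=0>\lambda_2$, and $G$ preserves a $\nu$-measurable line field.
\end{itemize}
\end{thmA}

Thus a finitely generated counterexample to Ghys's question would have to fall in the second case for every admissible $\mu$ and every ergodic stationary $\nu$. We are not able to exclude this, so we do not settle the question in full. For area-preserving groups the second case cannot occur, and we obtain Margulis's alternative on every closed invariant set.

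\begin{corA}\label{cor:surface}
Let $M$ be a closed surface and let $G\leq\Diff^{1+\alpha}(M)$ have no nonabelian free subgroup.
\begin{enumerate}
\item If $G$ preserves area, then every nonempty closed $G$-invariant subset of $M$ carries a $G$-invariant probability measure.
\item If $G$ is finitely generated and $\mu$ is admissible, then the random walk $(f^n_\omega)$ driven by $\mu$ has zero fibrewise topological entropy. Moreover, for every $x\in M$, almost surely $\limsup_n\frac1n\log\|D_xf^n_\omega\|\leq 0$.
\end{enumerate}
\end{corA}

These statements follow from two independent criteria for freeness, which are not restricted to surfaces.

\begin{thmA}\label{teo:hyp}
Let $G\leq\Diff^{1+\alpha}(M)$ be finitely generated, let $\mu$ be admissible, and suppose that some ergodic $\mu$-stationary measure is hyperbolic. Let $u,v$ be independent elements of $G$ with law $\mu^{*N}$. With probability tending to $1$ as $N\to\infty$:
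\begin{itemize}
\item $u$ and $v$ freely generate an undistorted subgroup of $G$, and each nontrivial element of this subgroup has a hyperbolic periodic point;
\item every pair of diffeomorphisms that is sufficiently $C^1$-close to $(u,v)$ also generates a free group of rank two.
\end{itemize}
\end{thmA}

Freeness of random pairs was proved for linear groups by Y.~Guivarc'h \cite{guivarch} and R.~Aoun \cite{aoun}, and for circle diffeomorphisms by Gilabert Vio \cite{GV2}. The last two papers give an exponential rate, which Theorem \ref{teo:hyp} does not. The second criterion allows zero exponents.

\begin{thmA}\label{teo:zariski}
Suppose that $d$ is even. Let $G\leq\Diff^{1+\alpha}(M)$ be finitely generated and let $\mu$ be admissible. If the derivative cocycle is Zariski dense over some ergodic $\mu$-stationary measure, then $G$ contains a nonabelian free group.
\end{thmA}

For the Dirac mass at a global fixed point, Theorem \ref{teo:zariski} reduces to a case of Tits's theorem. In general it can be read as a version of that theorem in which a representation is replaced by the derivative cocycle.

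\begin{rmk}
Our free groups need not come from ping-pong pairs in the sense of \cite{GV}. The action of $\SL_2(\Z)$ on the torus satisfies the hypotheses of Theorems \ref{teo:hyp} and \ref{teo:zariski}, and it has no such pair because it preserves area.
\end{rmk}

Both proofs take place in Pesin charts, following A.~Katok \cite{katok,KM}. The difficulty in Theorem \ref{teo:hyp} is that Pesin theory only describes typical words, while freeness concerns all words in $u$ and $v$. We organize the charts in a countable graph, an idea borrowed from O.~Sarig \cite{sarig}, and show that all these words can be read in the graph (Proposition \ref{prop:graph}). For Theorem \ref{teo:zariski} we follow a typical orbit forwards and then a second one backwards from the same point. In transverse position this produces a saddle even when some exponents vanish (Proposition \ref{prop:theta}). The use of transverse discs there is inspired by \cite{HX}. We also rely on the invariance principle of F.~Ledrappier \cite{ledrappier} and of A.~Avila and M.~Viana \cite{AV}. The distinction between random and nonrandom Oseledets lines behind Theorem \ref{teo:surface} is familiar from the work of A.~Brown and F.~Rodriguez Hertz \cite{BRH}.

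\section{Preliminaries}\label{sec:prelim}

This section collects standard facts on skew products, algebraic hulls and Pesin charts. General references are \cite{arnold,KM,zimmer}.

\subsection*{Notation}
Fix a Riemannian metric on $M$, a finitely generated $G\leq\Diff^{1+\alpha}(M)$ and an admissible $\mu$ with support $S$. Let $\Omega=S^\Z$, with the shift $\sigma$ and the measure $\PP=\mu^{\Z}$. Write $\omega_{[i,j)}=(\omega_i,\dots,\omega_{j-1})$ and $f^n_\omega=\omega_{n-1}\cdots\omega_0$. Words are read in the order in which their letters act, so $(s_0,\dots,s_{n-1})$ represents $s_{n-1}\cdots s_0$ and its inverse is $(s_{n-1}^{-1},\dots,s_0^{-1})$. The projective space of a vector space $W$ is $\Pj W$.

\subsection*{The skew product}
On $X=\Omega\times M$ define $T(\omega,x)=(\sigma\omega,\omega_0x)$. Points of $X$ are written $p=(\omega,x)$. An ergodic $T$-invariant probability measure $m$ has Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$ along $M$. Put $\lambda_0=+\infty$ and $\lambda_{d+1}=-\infty$. If $\lambda_k>\lambda_{k+1}$, Oseledets' theorem gives an invariant splitting
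\[
T_xM=E^{\mathrm f}(p)\oplus E^{\mathrm s}(p)
\]
into a \emph{fast} space, of dimension $k$, and a \emph{slow} space. They are measurable with respect to the past $\cB^-$ and the future $\cB^+$ respectively. Here $\cB^-$ is the $\sigma$-algebra generated by $x$ and $(\omega_j)_{j<0}$, and $\cB^+$ is generated by $x$ and $(\omega_j)_{j\geq0}$.

We write $m^x$ for the conditional measures of $m$ given $x$. When $m$ projects to $\PP$, we write $m_\omega$ for the conditional law of $x$ given $\omega$, so that $(\omega_0)_*m_\omega=m_{\sigma\omega}$.

The \emph{time reversal} $\iota(\omega,x)=((\omega_{-1-j}^{-1})_{j},x)$ conjugates $T$ to $T^{-1}$. The measure $\iota_*m$ has exponents $-\lambda_d\geq\dots\geq-\lambda_1$, and $\iota$ exchanges fast and slow spaces.

An ergodic stationary measure $\nu$ is quasi-invariant under $G$. It determines an ergodic $T$-invariant measure $m_\nu$ projecting to $\PP$, namely the natural extension of $\mu^\N\otimes\nu$, and the exponents of $\nu$ are by definition those of $m_\nu$. Under $m_\nu$ the sequence $(\omega_j)_{j\geq0}$ is independent of $\cB^-$. Hence past and future are independent given $x$. The forward steps $\omega_0,\omega_1,\dots$ and the backward steps $\omega_{-1}^{-1},\omega_{-2}^{-1},\dots$ each drive a Markov chain on $M$ with stationary measure $\nu$. At the point $x$, these chains take the step $g\in S$ with the positive probabilities
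\[
\mu_x^+(g)=\mu(g)\qquad\text{and}\qquad \mu_x^-(g)=\mu(g)\frac{d(g^{-1})_*\nu}{d\nu}(x).
\]

\subsection*{The invariance principle}

\begin{teo}[{\cite[Theorem B]{AV}, see also \cite{ledrappier}}]\label{teo:IP}
Let $\tau$ be an automorphism of a standard probability space $Y$. Let $\cB$ be a sub-$\sigma$-algebra with $\tau^{-1}\cB\subseteq\cB$ whose iterates generate. Let $(F_y)_{y\in Y}$ be a $\cB$-measurable family of $C^1$ diffeomorphisms of a closed manifold, with $\|DF_y^{\pm1}\|$ uniformly bounded. Let $(\rho_y)$ be a measurable family of probability measures with $(F_y)_*\rho_y=\rho_{\tau y}$. If the fibrewise Lyapunov exponents are nonnegative at $\rho_y$-almost every point for almost every $y$, then $y\mapsto\rho_y$ is $\cB$-measurable modulo null sets.
\end{teo}

The first half of the next lemma goes back to P.~Baxendale \cite{baxendale} and H.~Crauel \cite{crauel}.

\begin{lema}\label{lema:invariant}
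Let $\nu$ be an ergodic stationary measure. If $\lambda_d\geq0$, then $\nu$ is $G$-invariant. If $\nu$ is $G$-invariant, then $\lambda_i=-\lambda_{d+1-i}$ for all $i$.
\end{lema}

\begin{proof}
For $m=m_\nu$, the measure $m_\omega$ depends only on $(\omega_j)_{j<0}$. If $\lambda_d\geq0$, Theorem \ref{teo:IP} says that it also depends only on $(\omega_j)_{j\geq0}$. It is then almost surely equal to $\nu$, which is therefore invariant. If $\nu$ is invariant, then $m_\nu=\PP\otimes\nu$ is preserved by $\iota$.
\end{proof}

\subsection*{Algebraic hulls}
Let $r\geq2$. By Furstenberg's lemma \cite[Section 3.2]{zimmer}, the stabilizer in $\GL_r(\R)$ of a probability measure on $\Pj\R^r$ is compact modulo scalars or preserves a finite union of proper nonzero subspaces. In both cases it lies in a real algebraic subgroup that does not contain $\SL_r(\R)$.

The orbits of $\GL_d(\R)$ are locally closed in the Grassmannians of its rational representations, and also in the space of probability measures on $\Pj\R^d$ \cite[Sections 3.1, 3.2]{zimmer}. Given an equivariant measurable map from $(M,\nu)$ to one of these spaces, the cocycle reduction lemma \cite[Lemma 5.2.11]{zimmer} shows that it takes almost all its values in one orbit, and conjugates the derivative cocycle into the corresponding stabilizer. So if $d\geq2$ and the cocycle is Zariski dense over $\nu$, the following hold.
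\begin{itemize}
\item[(Z1)] In a bundle associated with $TM$ by a rational representation, every $G$-invariant $\nu$-measurable subbundle has $\SL(T_xM)$-invariant fibres.
\item[(Z2)] There is no $G$-invariant $\nu$-measurable family of probability measures on the spaces $\Pj T_xM$.
\end{itemize}

\subsection*{Charts and saddles}
Given $0\leq k\leq d$, write vectors of $\R^d=\R^k\times\R^{d-k}$ as $z=(\xi,\eta)$. We use the norm $|z|=\max(|\xi|,|\eta|)$, with Euclidean norms on the factors, and denote by $Q$ its closed unit ball.

Fix $r_0>0$ such that balls of radius $r_0$ in $M$, and their images by elements of $S$, have diameter less than the injectivity radius. A \emph{chart} is a map $\psi=\exp_x\circ\, C$, where $C\colon\R^d\to T_xM$ is a linear isomorphism of norm less than $r_0$. Its inverse $C^{-1}\circ\exp_x^{-1}$ is defined on the open ball about $x$ whose radius is the injectivity radius. Charts form an open subset of the frame bundle, hence a separable metrizable space.

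\begin{lema}[Pesin charts]\label{lema:charts}
Let $m$ be ergodic with $\lambda_k>\lambda_{k+1}$, and let $\epsilon,\delta>0$. There is a measurable family of charts $\psi_p=\exp_x\circ\, C_p$, where $C_p$ sends the two factors of $\R^d$ to $E^{\mathrm f}(p)$ and $E^{\mathrm s}(p)$, such that almost surely
\[
F_p:=\psi_{Tp}^{-1}\circ\omega_0\circ\psi_p=(A_p\oplus B_p)+\phi_p\quad\text{on }Q,
\]
with $\|A_p^{-1}\|\leq e^{-\lambda_k+\epsilon}$, $\|B_p\|\leq e^{\lambda_{k+1}+\epsilon}$, $\phi_p(0)=0$ and $\|D_z\phi_p\|\leq\frac\delta2|z|^\alpha$.
\end{lema}

\begin{proof}
The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM} gives tempered isomorphisms $\widetilde C_p$ that put the derivative in the required block form, with $\epsilon/2$ in place of $\epsilon$. Let $H$ be a common H\"older constant for the derivatives of the maps $\exp_{gx}^{-1}\circ g\circ\exp_x$, $g\in S$, on balls of radius $r_0$. By the tempering kernel lemma \cite[Lemma S.2.12]{KM} there is a measurable $r(p)>0$ with $e^{-\epsilon/2}\leq r(Tp)/r(p)\leq e^{\epsilon/2}$ and
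\[
r(p)\|\widetilde C_p\|<r_0,\qquad e^{\epsilon}H\,r(p)^\alpha\,\|\widetilde C_{Tp}^{-1}\|\,\|\widetilde C_p\|^{1+\alpha}\leq\delta/2.
\]
Take $C_p=r(p)\widetilde C_p$.
\end{proof}

Let $\theta,\delta>0$ satisfy $\theta+2\delta<1$, and put $\kappa=\theta+\delta$. We call a $C^1$ map $F\colon Q\to\R^d$ a \emph{saddle} if $F=(A\oplus B)+\phi$ with
\[
\|A^{-1}\|\leq\theta,\qquad \|B\|\leq\theta,\qquad |\phi(0)|<\delta,\qquad \max_{z\in Q}\|D_z\phi\|<\delta.
\]
This condition is $C^1$-open. The cases $k=0$ and $k=d$ are allowed.

\begin{lema}\label{lema:saddles}
Let $F_j=(A_j\oplus B_j)+\phi_j$, $0\leq j<n$, be saddles. Call \emph{orbit} a sequence $z_j=(\xi_j,\eta_j)\in Q$, $0\leq j\leq n$, with $F_j(z_j)=z_{j+1}$.
\begin{enumerate}
\item There is an orbit with $z_n=z_0$. The derivative of $F_{n-1}\circ\dots\circ F_0$ at $z_0$ has no eigenvalue with modulus in $(\kappa^n,\kappa^{-n})$.
\item For each $(\xi,\eta)\in Q$ there is a unique orbit with $\eta_0=\eta$ and $\xi_n=\xi$, and it depends continuously on $(\xi,\eta)$. If $|\phi_j|\leq\zeta$ on $Q$ for all $j$, then $|\xi_0|$ and $|\eta_n|$ are at most $\theta^n+\zeta/(1-\theta)$.
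\end{enumerate}
\end{lema}

\begin{proof}
The equations $F_j(z_j)=z_{j+1}$ read
\begin{equation}\label{eq:orbit}
\xi_j=A_j^{-1}\big(\xi_{j+1}-\phi_j^1(z_j)\big),\qquad \eta_{j+1}=B_j\eta_j+\phi^2_j(z_j),
\end{equation}
where $\phi_j=(\phi_j^1,\phi_j^2)$. Since $|\phi_j|<2\delta$ on $Q$, with either boundary condition the right-hand sides define a $\kappa$-Lipschitz self-map of a product of copies of $Q$. The contraction principle gives existence, uniqueness and continuity. The bound in (2) follows by iterating \eqref{eq:orbit}.

Let $(v_j)_{j\in\Z}$ be an orbit of the derivatives along the periodic orbit. The second component of $v_j$ has norm at most $\kappa|v_{j-1}|$, and the first has norm at most $\theta(|v_{j+1}|+\delta|v_j|)$. As $\theta/(1-\theta\delta)\leq\kappa$, we get $|v_j|\leq\kappa\max(|v_{j-1}|,|v_{j+1}|)$. Therefore $|v_0|\leq\kappa^i\max_{|j|\leq i}|v_j|$ for all $i$. An eigenvalue with modulus in $(\kappa^n,\kappa^{-n})$ would give a nonzero orbit for which the right-hand side tends to $0$.
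\end{proof}

\section{Proofs}

\subsection*{Hyperbolic measures}
We begin with a statement in which smoothness plays no part. It says that a countable graph that reads typical sequences in a stationary way can read all reduced words in two long random words.

\begin{prop}\label{prop:graph}
Let $\Gamma$ be a directed graph with countable vertex set $V$ and edges labelled by elements of $S$. Let $m$ be an ergodic $T$-invariant measure projecting to $\PP$. Let $c\colon X\to V$ be a measurable map such that, almost surely, an edge labelled $\omega_0$ goes from $c(p)$ to $c(Tp)$.

Let $u,v$ be independent words with law $\mu^{\otimes N}$. With probability tending to $1$ as $N\to\infty$, there is a finite subgraph of $\Gamma$ in which every nonempty cyclically reduced word in $u^{\pm1},v^{\pm1}$ has a positive power that labels a closed path.
\end{prop}

\begin{proof}
For $a\in V$ and a word $w$ in $S$, let $R(a,w)$ be the set of endpoints of the paths that start at $a$ and are labelled $w$. Let $\pi_\omega$ be the law of $c(\omega,\cdot)$ under $m_\omega$. Probability measures on $V$ are compared in the $\ell^1$ norm.

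\smallskip
\emph{Step 1: a typical path can merge into a definite proportion of the others.} For $p=(\omega,x)$ and integers $i\leq j$, set
\[
Y_{i,j}(p)=\big\{y\in M \mid c(T^j(\omega,y))\in R\big(c(T^ip),\omega_{[i,j)}\big)\big\}.
\]
Paths can be extended along orbits. So for almost every $p$ this set increases, modulo $m_\omega$, when $i$ decreases or $j$ increases. We also have $Y_{i,j}(Tp)=\omega_0Y_{i+1,j+1}(p)$. Hence $\sup_{i,j}m_\omega(Y_{i,j}(p))$ is $T$-invariant, and almost surely equals a constant $\beta$. Since $V$ is countable, $m_\omega(Y_{0,0}(p))=\pi_\omega(c(p))$ is almost surely positive. Thus $\beta>0$, and almost surely
\[
\pi_{\sigma^n\omega}\big(R(c(T^{-n}p),\omega_{[-n,n)})\big)=m_\omega(Y_{-n,n}(p))\xrightarrow[n\to\infty]{}\beta .
\]
For probability measures $\pi,\pi'$ on $V$, a word $w$ and $b>0$, put
\[
D_b(\pi,w,\pi')=\pi\{a\in V\mid \pi'(R(a,w))<b\}.
\]
Given $\omega$, the vertex $c(T^{-n}p)$ has law $\pi_{\sigma^{-n}\omega}$. We conclude that
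\begin{equation}\label{eq:merge}
\EE\big[D_{3\beta/4}(\pi_{\sigma^{-n}\omega},\omega_{[-n,n)},\pi_{\sigma^n\omega})\big]\xrightarrow[n\to\infty]{}0 .
\end{equation}

\emph{Step 2: passing to finite words.} For a word $w$ of length $2n$, let $\pi[w]=\EE[\pi_\omega\mid\omega_{[-n,n)}=w]$. By martingale convergence and the countability of $V$,
\[
\epsilon_n:=\EE\big\|\pi_\omega-\pi[\omega_{[-n,n)}]\big\|\xrightarrow[n\to\infty]{}0 .
\]
Let $n=\lfloor N/4\rfloor$. For a word $s$ of length $N$, let $P_s$ be the law of $(c(T^jp))_{0\leq j\leq N}$ conditioned on $\omega_{[0,N)}=s$. It is carried by paths labelled $s$. Denote by $\pi^{\mathrm{in}}_s$ and $\pi^{\mathrm{out}}_s$ its marginals at times $n$ and $N-n$. These are the conditional expectations of $\pi_{\sigma^n\omega}$ and $\pi_{\sigma^{N-n}\omega}$ given $\omega_{[0,N)}=s$. If $s$ has law $\mu^{\otimes N}$, Jensen's inequality therefore gives
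\begin{equation}\label{eq:window}
\EE\big\|\pi^{\mathrm{in}}_s-\pi[s_{[0,2n)}]\big\|\leq\epsilon_n,\qquad
\EE\big\|\pi^{\mathrm{out}}_s-\pi[s_{[N-2n,N)}]\big\|\leq\epsilon_n .
\end{equation}
Since $\mu$ is symmetric, this applies to each of the four words $u^{\pm1},v^{\pm1}$.

Let $(t,s)$ be one of the twelve ordered pairs of symbols $u^{\pm1},v^{\pm1}$ with $s\neq t^{-1}$. The last $2n$ letters of $t$ followed by the first $2n$ letters of $s$ form a word with law $\mu^{\otimes4n}$. For $s=t$ this holds because $4n\leq N$, and otherwise because $u$ and $v$ are independent. Adding independent letters on both sides, we realize this word as $\omega_{[-2n,2n)}$ for a sequence $\omega$ with law $\PP$. Then $w_{ts}:=\omega_{[-n,n)}$ consists of the last $n$ letters of $t$ and the first $n$ letters of $s$. By \eqref{eq:window}, the distances
\[
\Delta=\|\pi_t^{\mathrm{out}}-\pi_{\sigma^{-n}\omega}\|,\qquad \Delta'=\|\pi_s^{\mathrm{in}}-\pi_{\sigma^{n}\omega}\|
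\]
have mean at most $2\epsilon_n$. Whenever $\Delta'\leq\beta/4$ we have
\[
D_{\beta/2}(\pi^{\mathrm{out}}_t,w_{ts},\pi^{\mathrm{in}}_s)\leq D_{3\beta/4}(\pi_{\sigma^{-n}\omega},\omega_{[-n,n)},\pi_{\sigma^n\omega})+\Delta .
\]
By \eqref{eq:merge}, the left-hand side tends to $0$ in probability. So with probability tending to $1$ it is less than $\beta/6$ for all twelve pairs. Fix $u,v$ with this property.

\smallskip
\emph{Step 3: concatenation.} Each symbol $t$ has three successors $s\neq t^{-1}$. Hence there is a finite set $V_t\subseteq V$ such that
\[
\pi_t^{\mathrm{out}}(V_t)>1-\beta/2,\qquad \pi_s^{\mathrm{in}}(R(a,w_{ts}))\geq\beta/2\quad\text{for all }a\in V_t,\ s\neq t^{-1}.
\]
Let $a\in V_t$ and $s\neq t^{-1}$. Under $P_s$, the event of being in $R(a,w_{ts})$ at time $n$ and the event of being in $V_s$ at time $N-n$ have probabilities with sum greater than $1$, so they intersect. This gives a path from $a$ to a vertex of $V_s$, labelled by the last $n$ letters of $t$ followed by the first $N-n$ letters of $s$. Choose one such path for each triple $(t,s,a)$. Their union is a finite subgraph.

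Let $w=(s_1,\dots,s_l)$ be a cyclically reduced word in the four symbols. Start at a vertex of $V_{s_l}$ and concatenate the chosen paths along the periodic word $www\cdots$. After each period we are back in the finite set $V_{s_l}$, so some vertex occurs twice at these times. We obtain a closed path which, after moving its base point by $n$ steps, is labelled by a positive power of $w$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:hyp}}]
We only use the following hypothesis, which $m_\nu$ satisfies when $\nu$ is hyperbolic:
\begin{itemize}
\item[(H)] there is an ergodic $T$-invariant measure $m$ that projects to $\PP$ and has no zero exponent.
\end{itemize}
Let $k$ be the number of positive exponents, and choose $\epsilon>0$ with $|\lambda_i|>2\epsilon$ for all $i$. Put $\theta=e^{-\epsilon}$ and choose $\delta>0$ with $\theta+2\delta<1$. The maps $F_p$ of Lemma \ref{lema:charts} are then saddles.

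For $g\in S$, let $U_g$ be the set of pairs of charts $(\psi,\psi')$ such that $\psi'^{-1}\circ g\circ\psi$ is defined on $Q$ and is a saddle. This set is open, and $(\psi_p,\psi_{Tp})\in U_{\omega_0}$ almost surely. Fix a metric on the space of charts and use the maximum metric on pairs. Let $\rho(p)>0$ be the distance from $(\psi_p,\psi_{Tp})$ to the complement of $U_{\omega_0}$. Enumerate a countable dense set $V$ of charts, and let $c(p)$ be its first element at distance less than $\min(\rho(p),\rho(T^{-1}p))$ from $\psi_p$. Then $(c(p),c(Tp))\in U_{\omega_0}$ almost surely. So Proposition \ref{prop:graph} applies to the graph on $V$ that has an edge labelled $g$ from $\psi$ to $\psi'$ whenever $(\psi,\psi')\in U_g$. Let $u,v$ satisfy its conclusion.

Let $w$ be a cyclically reduced word of length $l\geq1$ in $u^{\pm1},v^{\pm1}$. Some power $w^j$ labels a closed path, of length $jlN$. By Lemma \ref{lema:saddles}(1), the diffeomorphism $w^j$ has a fixed point at which no eigenvalue has modulus in $(\kappa^{jlN},\kappa^{-jlN})$. In particular $w\neq\mathrm{id}$. Every nontrivial reduced word is conjugate to such a $w$. Hence $\langle u,v\rangle$ is free of rank two, and its nontrivial elements have hyperbolic periodic points.

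Let $\Lambda$ be the maximum of $\|D_xg\|$ over $g\in S$ and $x\in M$. The eigenvalue bound gives $\Lambda^{|w|_S}\geq\kappa^{-lN}$, where $|\cdot|_S$ is the word length in $G$. So $|w|_S$ is at least a fixed positive multiple of $l$. A reduced word becomes cyclically reduced after appending at most one symbol, and it follows that $\langle u,v\rangle$ is undistorted.

Finally, replacing $u$ by $u\circ h$ amounts to replacing the first letter $g$ of $u$ by $gh$, and the last letter of $u^{-1}$ by $h^{-1}g^{-1}$. The same goes for $v$. We used finitely many edges and being a saddle is an open condition, so the argument is unchanged when $h$ is $C^1$-close to the identity.
\end{proof}

\subsection*{Transverse Oseledets spaces}
The next proposition is what allows us to handle zero exponents.

\begin{prop}\label{prop:theta}
Let $d=2k$ and let $m$ be an ergodic $T$-invariant measure with $\lambda_k>\lambda_{k+1}$. Suppose that for almost every $x$ and $m^x\otimes m^x$-almost every $(p,p')$,
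\[
E^{\mathrm f}(p)\cap E^{\mathrm f}(p')=0\qquad\text{and}\qquad E^{\mathrm s}(p)\cap E^{\mathrm s}(p')=0 .
\]
Then $G$ contains a nonabelian free group.
\end{prop}

\begin{proof}
The hypotheses are preserved by time reversal, and either $\lambda_{k+1}<0$ or $\lambda_k>0$. So we may assume that $\lambda_{k+1}<0$. Choose $\chi\in\R$ and $\epsilon>0$ with
\[
\lambda_{k+1}+3\epsilon<\chi<\min(\lambda_k,0)-3\epsilon .
\]
Put $\theta=e^{-\epsilon}$, choose $\delta>0$ with $\theta+2\delta<1$, and take the charts of Lemma \ref{lema:charts}. Fix a countable base for the topology of the space of charts. The hypothesis allows us to choose:
\begin{itemize}
\item points $q_1,q_2,q_3\in X$ over a common point $y\in M$, with pairwise transverse slow spaces, such that each $\psi_{q_i}$ lies in the support of the law of $p\mapsto\psi_p$;
\item points $p_1,p_2,p_3\in X$ over a common point $x\in M$, with pairwise transverse fast spaces, such that Lemma \ref{lema:charts} holds along their backward orbits, and these orbits visit each set $\{p\mid\psi_p\in U\}$, for $U$ in the base, with frequency equal to its measure.
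\end{itemize}
Define $I_i\colon\R^k\to T_xM$ and $J_i\colon\R^k\to T_yM$ by $I_i\xi=C_{p_i}(\xi,0)$ and $J_i\eta=C_{q_i}(0,\eta)$. For $i\neq i'$, the linear maps
\begin{equation}\label{eq:transverse}
(\xi,\xi')\mapsto I_i\xi-I_{i'}\xi',\qquad (\eta,\eta')\mapsto J_i\eta-J_{i'}\eta'
\end{equation}
are isomorphisms. Let $\gamma>0$ be such that all their inverses have norm at most $1/\gamma$, and fix $0<\tau<\gamma/2$.

\begin{claim}
There are $g_1,g_2,g_3\in G$, numbers $r,r'>0$ and continuous maps $a_i\colon Q\to T_yM$, $b_i\colon Q\to T_xM$ such that for all $z=(\xi,\eta)\in Q$,
\[
g_i\big(\exp_y(r\,a_i(z))\big)=\exp_x(r'b_i(z)),\qquad |a_i(z)-J_i\eta|\leq\tau,\qquad |b_i(z)-I_i\xi|\leq\tau,
\]
and $r|a_i(z)|$ is less than the injectivity radius.
\end{claim}

To prove the claim, take a small $r\in(0,1)$ and put $\zeta=e^{\epsilon-\chi}\delta r^\alpha$. We require that $\zeta<\delta$, that $r_0\zeta/(1-\theta)\leq\tau/4$, and that $r(r_0+\tau)$ is less than the injectivity radius. Let $U_i$ be a basic neighbourhood of $\psi_{q_i}$ so small that
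\begin{equation}\label{eq:near}
\big|r^{-1}\exp_y^{-1}(\psi(rz))-C_{q_i}z\big|\leq\tau/2\qquad\text{for all }\psi\in U_i,\ z\in Q .
\end{equation}
The integers $n\geq0$ with $\psi_{T^{-n}p_i}\in U_i$ have a positive density. We can therefore choose such integers $n_i=n_i(N)$ with $n_i/N\to1$ as $N\to\infty$. Fix $N$ so large that $\chi_i=\chi N/n_i$ satisfies $|\chi_i-\chi|\leq\epsilon$, and that $r_0\theta^{n_i}\leq\tau/4$, for $i=1,2,3$.

We now shrink the charts along the orbit from $T^{-n_i}p_i$ to $p_i$, using the scale $re^{j\chi_i}$ at step $j$. The final scale $r'=re^{N\chi}$ does not depend on $i$. The transition maps become
\[
z\longmapsto \frac{1}{re^{(j+1)\chi_i}}\,F_{T^{j-n_i}p_i}\big(re^{j\chi_i}z\big),\qquad 0\leq j<n_i .
\]
Their linear parts are the old ones multiplied by $e^{-\chi_i}$, and both $e^{\chi_i-\lambda_k+\epsilon}$ and $e^{\lambda_{k+1}+\epsilon-\chi_i}$ are at most $\theta$. Since $\chi_i<0$, their nonlinear parts vanish at $0$ and have derivative of norm at most $\zeta$ on $Q$. So these maps are saddles.

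For $z=(\xi,\eta)\in Q$, Lemma \ref{lema:saddles}(2) gives an orbit from $z^-=(\xi^-,\eta)$ to $z^+=(\xi,\eta^+)$. It depends continuously on $z$, and $r_0|\xi^-|$ and $r_0|\eta^+|$ are at most $\tau/2$. Let $g_i$ be the product of the $n_i$ letters leading from $T^{-n_i}p_i$ to $p_i$, and set
\[
a_i(z)=r^{-1}\exp_y^{-1}\big(\psi_{T^{-n_i}p_i}(rz^-)\big),\qquad b_i(z)=C_{p_i}z^+ .
\]
The claim follows from \eqref{eq:near} and the bound $\|C_p\|<r_0$.

\smallskip
We show that $g_2^{-1}g_1$ and $g_3^{-1}g_1$ generate a free group of rank two. After formal cancellation, a nontrivial reduced word in these elements has the form
\[
w=g_{i_{2l}}^{-1}\,g_{i_{2l-1}}\cdots g_{i_2}^{-1}\,g_{i_1},\qquad l\geq1,\quad i_j\neq i_{j+1}.
\]
Fix a unit vector $e\in\R^k$. We look for $z_j=(\xi_j,\eta_j)\in Q$, $1\leq j\leq 2l$, with $\eta_1=0$, $\eta_{2l}=e$ and, for $j<2l$,
\[
b_{i_j}(z_j)=b_{i_{j+1}}(z_{j+1})\quad(j\text{ odd}),\qquad a_{i_j}(z_j)=a_{i_{j+1}}(z_{j+1})\quad(j\text{ even}).
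\]
Invert the maps \eqref{eq:transverse}. The equation for odd $j$ then says that $(\xi_j,\xi_{j+1})$ equals a continuous function of $(z_j,z_{j+1})$ of norm at most $2\tau/\gamma<1$. The equation for even $j$ says the same of $(\eta_j,\eta_{j+1})$. Together with the conditions on $\eta_1$ and $\eta_{2l}$, this prescribes each coordinate exactly once. The system is thus a fixed point equation for a continuous self-map of $Q^{2l}$, and Brouwer's theorem provides a solution.

By the claim, $w$ sends $\exp_y(r\,a_{i_1}(z_1))$ to $\exp_y(r\,a_{i_{2l}}(z_{2l}))$. These points are distinct, because
\[
|a_{i_1}(z_1)|\leq\tau<\gamma-\tau\leq|J_{i_{2l}}e|-\tau\leq|a_{i_{2l}}(z_{2l})| .
\]
Hence $w\neq\mathrm{id}$.
\end{proof}

From now on $\nu$ is an ergodic stationary measure and $X$ carries the measure $m_\nu$. Transversality will come from the following zero-one law, a variant of a classical argument of Furstenberg (compare \cite{EM}).

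\begin{lema}\label{lema:subspace}
Let $W\to M$ be a vector bundle with a linear action of $G$ covering the action on $M$. Let $\ell(p)\subseteq W_x$ be a line satisfying $\ell(Tp)=\omega_0\ell(p)$ and measurable with respect to $\cB^+$ or to $\cB^-$. Let $\vartheta_x$ be its law given $x$. Then there is a $G$-invariant $\nu$-measurable subbundle $L\subseteq W$ such that, for almost every $x$, we have $\vartheta_x(\Pj L_x)=1$ and $\vartheta_x(\Pj L')=0$ for all proper subspaces $L'\subset L_x$.
\end{lema}

\begin{proof}
Run the forward or the backward chain, according to the measurability of $\ell$, and let $\gamma_n\in G$ be the product of its first $n$ steps. By the Markov property, the law of $\ell$ given $x$ and these steps is $(\gamma_n^{-1})_*\vartheta_{\gamma_nx}$. In particular
\begin{equation}\label{eq:harmonic}
\vartheta_x=\sum_{g\in S}\mu_x^\pm(g)\,(g^{-1})_*\vartheta_{gx}.
\end{equation}
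Let $r$ be the least integer for which the function
\[
h(x)=\max\{\vartheta_x(\Pj L)\mid L\subseteq W_x,\ \dim L=r\}
\]
is not almost everywhere zero. The maximum exists, and $h$ is measurable, by upper semicontinuity. By \eqref{eq:harmonic}, the stationary sequence $h(\gamma_nx)$ is a bounded submartingale. It converges, so by stationarity it is constant in $n$. Hence $h$ is $G$-invariant, and almost everywhere equal to a constant $h_0>0$.

Take $x$ in a $G$-invariant conull set on which these facts hold, and let $L$ attain the maximum at $x$. By \eqref{eq:harmonic}, the subspace $gL$ attains the maximum at $gx$ for all $g\in S$, and so for all $g\in G$. The martingale $\vartheta_{\gamma_nx}(\Pj\gamma_nL)$ is therefore constantly equal to $h_0$. It converges to the indicator function of the event $\ell\subseteq L$, so $h_0=1$. By minimality of $r$, subspaces of smaller dimension have mass zero. Thus $L$ is the span of the support of $\vartheta_x$, and these spans form the required subbundle.
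\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:surface}}]
If $\lambda_2\geq0$, Lemma \ref{lema:invariant} shows that $\nu$ is invariant and that $\lambda_1=-\lambda_2$, so both exponents vanish. Suppose that $\lambda_2<0$. By Theorem \ref{teo:hyp} the measure $\nu$ is not hyperbolic, so $\lambda_1=0$. Apply Lemma \ref{lema:subspace} with $W=TM$ to the lines $E^{\mathrm f}$ and $E^{\mathrm s}$. If $G$ preserved no $\nu$-measurable line field, both lines would have atomless laws given $x$. Proposition \ref{prop:theta} would then produce a nonabelian free subgroup of $G$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:surface}}]
(1) Let $K$ be a nonempty closed invariant set. The probability measures on $K$ form a compact space, so it suffices to treat finitely generated $G$. Choose an admissible $\mu$ and an ergodic stationary measure $\nu$ on $K$. Since area is preserved, $\lambda_1+\lambda_2=0$. So $\nu$ is in the first case of Theorem \ref{teo:surface}.

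(2) Suppose that the fibrewise topological entropy is positive. By the relative variational principle \cite{LW}, some ergodic $T$-invariant measure projecting to $\PP$ has positive fibre entropy. The fibre entropy is at most the sum of the positive exponents \cite{BB}. Applying this to $T$ and to $T^{-1}$ gives $\lambda_1>0>\lambda_2$. Then (H) holds, and the proof of Theorem \ref{teo:hyp} yields a nonabelian free subgroup, a contradiction.

Now fix a unit vector $e\in T_xM$, and consider the Markov chain $(\omega_n,[Df^n_\omega e])$ on $S\times\Pj TM$. The law of large numbers for Feller chains \cite[Section 1]{FK} shows that almost surely
\[
\limsup_{n\to\infty}\frac1n\log|Df^n_\omega e|\leq\sup_{\hat\nu}\sum_{g}\mu(g)\int\log\frac{|Dg\,e'|}{|e'|}\,d\hat\nu([e']),
\]
where $\hat\nu$ ranges over the ergodic stationary measures on $\Pj TM$. By Birkhoff's theorem, each term of the supremum is at most the top exponent of the projection of $\hat\nu$ to $M$. This exponent is zero by Theorem \ref{teo:surface}. We conclude by letting $e$ run through a basis of $T_xM$.
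\end{proof}

\subsection*{Zariski dense cocycles}
In the next two statements we assume that $d\geq2$ and that the derivative cocycle is Zariski dense over $\nu$.

\begin{lema}\label{lema:generic}
Let $\Phi(p)$ be a partial flag of fixed type in $T_xM$, invariant under the derivative cocycle and measurable with respect to $\cB^+$ or to $\cB^-$. For almost every $x$, its law given $x$ vanishes on all proper algebraic subsets of the flag manifold.
\end{lema}

\begin{proof}
Embed the flag manifold equivariantly in a projective space, and compose with the Veronese embedding of degree $n$. Let $W_n$ be the linear span of the image. Every proper algebraic subset of the flag manifold is sent into a hyperplane of $W_n$ for some $n$. Apply Lemma \ref{lema:subspace} to the bundle associated with $W_n$. The fibres of the resulting subbundle contain the image of some flag, and are $\SL(T_xM)$-invariant by (Z1). Since $\SL(T_xM)$ acts transitively on flags, the subbundle is the whole bundle. So hyperplanes have mass zero.
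\end{proof}

For independent random matrices the following is the theorem of Guivarc'h--Raugi and Gol'dsheid--Margulis \cite{GR,GM}, and for cocycles over an invariant measure see \cite{BF}. We include a proof for stationary measures. It uses holonomy loops in the spirit of \cite{AV2}.

\begin{prop}\label{prop:simple}
The exponents of $\nu$ are pairwise distinct.
\end{prop}

\begin{proof}
Suppose that an Oseledets space $E$ has dimension at least $2$. Write $T_xM=E_>\oplus E\oplus E_<$, where $E_>$ and $E_<$ are the sums of the Oseledets spaces with larger and smaller exponents. The flag $\Phi=(E_>,E_>\oplus E)$ is $\cB^-$-measurable, and the flag $\Psi=(E_<,E_<\oplus E)$ is $\cB^+$-measurable.

For arbitrary flags $\Phi=(\Phi_1,\Phi_2)$ and $\Psi=(\Psi_1,\Psi_2)$ of these two types, put $\overline\Phi=\Phi_2/\Phi_1$ and $\overline\Psi=\Psi_2/\Psi_1$. Call them \emph{opposite} if $\Phi_1\oplus\Psi_2=\Phi_2\oplus\Psi_1=T_xM$. In that case $\Phi_2\cap\Psi_2$ maps isomorphically onto both quotients, which defines an isomorphism $h_{\Psi\Phi}\colon\overline\Phi\to\overline\Psi$.

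By the usual averaging argument there is a $T$-invariant measurable family of probability measures $\rho_p$ on $\Pj E(p)$. Let $\rho^-$ and $\rho^+$ be its images in $\Pj\overline\Phi$ and $\Pj\overline\Psi$. The cocycle induced on $\overline\Psi$ is bounded, has bounded inverse, and is $\cB^+$-measurable in suitable orthonormal frames. It has a single Lyapunov exponent, so its projective action has zero exponents. By Theorem \ref{teo:IP}, the family $\rho^+$ is $\cB^+$-measurable. The same argument for $T^{-1}$ shows that $\rho^-$ is $\cB^-$-measurable. Past and future are independent given $x$. So for almost every $x$, and almost every pair of an independently chosen past $a$ and future $b$,
\begin{equation}\label{eq:match}
(h_{\Psi(b)\Phi(a)})_*\,\rho^-(a)=\rho^+(b).
\end{equation}
If $E=T_xM$, this says that $\rho_p$ depends only on $x$, contradicting (Z2). Assume then that $E\neq T_xM$.

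By Fubini's theorem we can fix a typical $x$ and a pair $(a,b)$ such that, for almost every $(a',b')$, equation \eqref{eq:match} holds for all four pairs in $\{a,a'\}\times\{b,b'\}$. Write $\Phi=\Phi(a)$ and $\Psi=\Psi(b)$, and identify $\overline\Phi$ with $E=\Phi_2\cap\Psi_2$. Define
\[
\mathrm{Hol}(\Phi',\Psi')=h_{\Psi\Phi}^{-1}\;h_{\Psi\Phi'}\;h_{\Psi'\Phi'}^{-1}\;h_{\Psi'\Phi}\in\GL(E).
\]
This is a regular map on the Zariski open set where the pairs involved are opposite. For almost every $(a',b')$, the element $\mathrm{Hol}(\Phi(a'),\Psi(b'))$ preserves $\rho^-(a)$. By Furstenberg's lemma it lies in a fixed algebraic group $H\leq\GL(E)$ that does not contain $\SL(E)$. By Lemma \ref{lema:generic} and Fubini's theorem, the law of $(\Phi(a'),\Psi(b'))$ vanishes on proper algebraic subsets. Hence all values of $\mathrm{Hol}$ lie in $H$.

Suppose that $E_<\neq0$. Take linear maps $K\colon E\to E_<$ and $K'\colon E_<\to E$ with $1-K'K$ invertible, and set
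\[
\Phi'=(E_>,\,E_>\oplus\operatorname{graph}K),\qquad \Psi'=(\operatorname{graph}K',\,E_<\oplus E).
\]
The pairs involved are opposite. The map $\mathrm{Hol}(\Phi',\Psi')$ sends $e\in E$ to the vector $e'\in E$ such that $e'+Ke'-e\in\operatorname{graph}K'$. Thus $\mathrm{Hol}(\Phi',\Psi')=(1-K'K)^{-1}$. If $E_<=0$, then $E_>\neq0$, and exchanging the roles of the two flags gives the values $1-K'K$ for $K\colon E\to E_>$ and $K'\colon E_>\to E$. In both cases $K'K$ can be any nilpotent map of rank one. So $H$ contains all transvections. These generate $\SL(E)$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{teo:zariski}}]
Write $d=2k$. Proposition \ref{prop:simple} gives $\lambda_k>\lambda_{k+1}$. The $k$-planes of $T_xM$ that meet a given $k$-plane nontrivially form a proper algebraic subset of the Grassmannian. By Lemma \ref{lema:generic}, two independent copies of $E^{\mathrm f}$ over the same point are therefore almost surely transverse, and the same is true of $E^{\mathrm s}$. Proposition \ref{prop:theta} applies to $m_\nu$.
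\end{proof}

\section{Open questions}

Two cases escape our methods.

\begin{qn}
Can the second case of Theorem \ref{teo:surface} occur? A negative answer would complete the solution of Ghys's question for closed surfaces. An instructive special case is that of a group of diffeomorphisms of the $2$-torus that preserves each leaf of an irrational linear foliation, and preserves no probability measure.
\end{qn}

\begin{qn}
Does Theorem \ref{teo:zariski} hold in odd dimension $d\geq3$? By Theorem \ref{teo:hyp} and Proposition \ref{prop:simple}, the only remaining case is a simple Lyapunov spectrum with exactly one zero exponent.
\end{qn}

\end{document}
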